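# Positive mass theorems and the Yamabe problem in quaternionic contact and CR geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact quaternionic contact manifold other than the sphere has Yamabe constant strictly below that of the sphere. This completes the solution of the quaternionic contact Yamabe problem. The same argument solves the octonionic contact Yamabe problem and the remaining five-dimensional case of the CR Yamabe minimizer problem, and it proves the positive mass conjectures of Shi and Wang. By a different method we prove the positive mass theorem for compact CR manifolds of every dimension at least five, with no sphericity, spin or pseudo-Einstein assumption.

## 1. Introduction

Throughout, $M$ is a smooth compact connected manifold without boundary, with one of the following structures.

| structure | dimension | homogeneous dimension $Q$ |
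|---|---|---|
| strictly pseudoconvex CR | $2n+1$ | $2n+2$ |
| quaternionic contact (qc) | $4n+3$ | $4n+6$ |
| octonionic contact (OC) | $15$ | $22$ |

As usual, a seven-dimensional qc structure is required to satisfy Duchemin's condition, so that the Biquard connection exists. Let $S$ be the model sphere. We call $M$ *spherical* if it is locally equivalent to $S$. Every OC manifold is spherical [SW2].

Put $a=(Q-2)/2$ and $2^*=2Q/(Q-2)$. The horizontal bundle $H$ carries a conformal class of metrics. Each metric $g$ determines a volume $dV$, a sub-Laplacian $\Delta=\operatorname{div}\nabla$ and a scalar curvature $R$. For a dimensional constant $b>0$, the operator $L=-b\Delta+R$ is conformally covariant: if $\tilde g=u^{2/a}g$, then
$$\tilde Lf=u^{1-2^*}L(uf),\qquad d\tilde V=u^{2^*}dV .$$
The Yamabe constant is
$$Y(M)=\inf_{f\ne0}\ \|f\|_{2^*}^{-2}\int_M fLf\,dV .$$
A positive minimizer gives a conformal metric of constant scalar curvature.

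### Known results

In the CR and qc cases $Y(M)\le Y(S)$, and strict inequality implies that a smooth positive minimizer exists (Jerison–Lee [JL1], Wang [Wa]). In all three cases the round metric attains $Y(S)$ [JL2, IMV, CLZ].

Kunkel [Ku] constructed qc normal coordinates in order to attack the qc Yamabe problem. Using them, Ivanov and Petkov [IP] proved $Y(M)<Y(S)$ for every non-spherical qc manifold. The spherical case remained open. Shi and Wang posed the corresponding positive mass conjecture and uniformization problem [SW1], and an OC positive mass conjecture [SW2].

For non-spherical CR manifolds with $n\ge2$, strict inequality is due to Jerison and Lee [JL3]. For spherical ones, Gamara and Yacoub [GY] found solutions that need not be minimizers. Cheng, Chiu and Yang [CCY] proved positivity of the mass and strict inequality for spherical manifolds with $n\ge3$, and for $n=2$ under an extra hypothesis on a Green function. Cheng and Chiu [CC] treated spherical spin five-manifolds.

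For $n=1$ the positive mass theorem holds on embeddable manifolds, by Cheng–Malchiodi–Yang [CMY] and Takeuchi [Ta], and it fails on Rossi spheres. For $n\geq2$ a general positive mass theorem is recorded as an open conjecture in [AHP]. The survey [Ch] describes this history and sketches an approach for pseudo-Einstein structures.

### New results

**Theorem A.** *Let $M$ be a qc manifold, an OC manifold, or a CR manifold of dimension at least five. Then $Y(M)<Y(S)$ unless $M$ is equivalent to $S$. In every case $Y(M)$ is attained by a smooth metric of constant scalar curvature.*

The new cases are all spherical qc manifolds, all OC manifolds, and the spherical CR five-manifolds not covered by [CCY, CC].

Let $M$ be spherical with $Y(M)>0$, and let $p\in M$. Choose a Heisenberg chart centred at $p$ and a metric that is flat in this chart. The Green function $G_p$ of $L$ differs from the flat fundamental solution by a smooth function. The value of this function at $p$ is the *mass* $A_p$.

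**Theorem B.** *Let $M$ be spherical, with $Q\ge6$ and $Y(M)>0$. Then the developing map is injective, and $M$ is the quotient of the domain of discontinuity of a convex cocompact group. Moreover $A_p\ge0$, with equality if and only if $M$ is equivalent to $S$.*

In the CR case we can remove sphericity. Call $p$ *flat to order $\ell$* if CR functions $(z',w')\in\mathbb C^n\times\mathbb C$ vanishing at $p$ embed a neighbourhood of $p$ as a hypersurface
$$\operatorname{Im}w'=|z'|^2+F(z',\operatorname{Re}w'),\qquad F=O(\rho^{\ell+2}),\qquad \rho^4=|z'|^4+(\operatorname{Re}w')^2. \tag{1.1}$$
If $Y(M)>0$ and $\ell>n$, the blow-up of $M$ by its Green function has an ADM-type mass $m(p)$, defined in §5. The condition $\ell>n=(Q-2)/2$ corresponds to the decay needed to define the Riemannian ADM mass. By the Chern–Moser normal form [CM], it holds everywhere when $n=1$, and exactly at the zeros of the Chern tensor when $n=2$. If $\ell>2n$, the normalized Green function is $\rho^{-2n}+A+o(1)$, and $m(p)$ is a positive multiple of $A$.

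**Theorem C.** *Let $M$ be a CR manifold of dimension $2n+1\ge5$, or an embeddable one of dimension three, with $Y(M)>0$. Let $p$ be flat to order $\ell>n$. Then $m(p)\ge0$, with equality if and only if $M$ is CR equivalent to $S$.*

Theorem C concerns blow-ups of smooth compact manifolds, which is the case that arises in the Yamabe problem. We do not treat abstract asymptotically flat ends.

### Methods

For Theorem B we compare two Green functions on the universal cover, following Schoen and Yau [SY]. We differentiate their ratio along the centre of the Heisenberg group. When $Q\ge6$ this gives a bounded solution of $Lh=0$, which must vanish. No Bochner formula is needed, so one proof covers all three geometries.

The proof of Theorem C follows the outline of Witten's argument [Wi], with $(n,0)$-forms in place of spinors. The Weitzenböck formula contains a Reeb derivative with no evident sign. We control it by the Hodge–Riemann relations on a Kähler filling (Proposition 4.2). For $n=1$ this inequality, and the use of the filling to prove it, are due to Takeuchi [Ta]. We also use Rumin's lift of a horizontal form [Ru], and a choice of primitive representative in the spirit of Berndtsson [Be].

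## 2. Proof of Theorem B

Write $S=N\cup\{\infty\}$, where $N$ is the complex, quaternionic or octonionic Heisenberg group. It has coordinates $x=(z,t)$ with $t$ central, dilations $\delta_s(z,t)=(sz,s^2t)$, and gauge $|x|=(|z|^4+|t|^2)^{1/4}$. We use the following standard facts; see [JL1, SW1, SW2].

- The flat and round metrics satisfy $g_N=U_S^{2/a}g_S$, where $U_S\asymp(1+|x|)^{2a}$. The flat operator $L_N=-b\Delta_N$ has fundamental solution $\Gamma=c|x|^{-2a}$, with $c>0$.
- There is an automorphism $\iota$ of $S$ with $|\iota x|=1/|x|$ and $\iota^*g_N=|x|^{-4}g_N$.
- Every automorphism of $S$ has an Iwasawa decomposition $\nu\circ\delta_s\circ k$, where $\nu$ is a left translation and $k$ is an isometry of $g_S$.
- Every equivalence between connected open subsets of $S$ extends to an automorphism (Liouville's theorem). Hence a spherical manifold has a developing map $\Phi:\widetilde M\to S$ on its universal cover, unique up to automorphisms of $S$.

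We also use the interior estimates for the hypoelliptic operator $L$, and Bony's Harnack inequality and strong maximum principle [Bo].

Since $Y(M)>0$, the first eigenfunction of $L$ gives a conformal metric $g$ with $R>0$. Lift it to $\widetilde M$. Conditions at infinity below are vacuous if $\widetilde M$ is compact.

**Minimum principle.** *Suppose that $Lh=0$ off a closed discrete subset of $\widetilde M$, that $h\to+\infty$ at each point of this subset, and that $\liminf h\ge0$ at infinity. Then $h>0$ everywhere or $h\equiv0$.*

Indeed, at a negative minimum we would have $Lh<0$. So $h\ge0$, and the strong maximum principle applies.

**Step 1: two Green functions.** Fix a lift $o$ of $p$ and a flat chart $x$ centred at $p$. Normalize $\Phi$ by $\Phi=\iota\circ x$ near $o$. Let $\Sigma=\Phi^{-1}(\infty)$, and define $U>0$ on $\widetilde M\setminus\Sigma$ by
$$\Phi^*g_N=U^{2/a}g .$$
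Then $LU=0$, and $U\to+\infty$ at each point of $\Sigma$.

Let $\chi$ be a cutoff with small support, equal to $1$ near $o$. The function $L(\chi U)$, extended by zero at $o$, is smooth and compactly supported. Since $\inf R>0$, the Riesz representation theorem gives $G_1\in L^2(\widetilde M)$ with $LG_1$ equal to this function. Interior estimates are uniform on $\widetilde M$, so $G_1$ is smooth and tends to zero at infinity.

Put $G=\chi U-G_1$. Then $LG=0$ off $o$, $G\to0$ at infinity, and $U-G$ is smooth near $o$. The minimum principle gives
$$0<G\le U. \tag{2.1}$$

**Step 2: the central derivative.** The vector field $T=\partial/\partial t_1$ generates automorphisms of $S$. It therefore extends smoothly to $S$ and lifts by $\Phi$ to $\widetilde M$. It preserves the flat volume $U^{2^*}dV$, so
$$\mathcal Tf:=U\,T(f/U)=Tf+\frac1{2^*}(\operatorname{div}T)f .$$
Thus $\mathcal T$ has smooth coefficients on all of $\widetilde M$. Define $\mathcal T_S$ on $S$ in the same way, using $U_S$.

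Let $h=\mathcal TG$. Since $T$ commutes with $L_N$, conformal covariance gives $Lh=0$ off $\Sigma$. Near $o$ we have $h=-\mathcal TG_1$, because $\mathcal TU=0$. Hence $h$ is a smooth solution of $Lh=0$ on all of $\widetilde M$.

**Step 3: $h$ is bounded.** We claim that, outside a compact neighbourhood of $o$,
$$|h|\le C\,G^{1-2/a}. \tag{2.2}$$

Lift a finite atlas of $M$. This gives constants $r_0,C$ such that each $y\in\widetilde M$ has a conformal chart $\psi$ onto a round ball $B\subset S$ of radius $r_0$ centred at $\psi(y)$, with
$$g=\phi^{2/a}\psi^*g_S,\qquad C^{-1}\le\phi\le C .$$
On this chart $\Phi=\nu\circ\delta_s\circ k\circ\psi$. Absorb the isometry $k$ into $\psi$. For $y$ far from $o$, the function $G^\psi=(\phi G)\circ\psi^{-1}$ is a positive solution of $L_SG^\psi=0$ on $B$.

Left translations preserve $g_N$ and $T$. The dilation $\delta_s$ pulls them back to $s^2g_N$ and $s^{-2}T$. Therefore
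$$\phi U=s^a\,U_S\circ\psi,\qquad \phi h=s^{-2}(\mathcal T_SG^\psi)\circ\psi. \tag{2.3}$$
The Harnack inequality and interior estimates on $B$ now give
$$|h(y)|\le Cs^{-2}G(y).$$

The concentric ball of radius $r_0/2$ contains a point at distance at least $r_0/4$ from $\infty$. At that point $G^\psi\le s^aU_S\le Cs^a$, by (2.1) and (2.3). By the Harnack inequality again, $G(y)\le Cs^a$. Eliminating $s$ proves (2.2).

Since $Q\ge6$, we have $a\ge2$, and so $h$ is bounded.

**Step 4: injectivity.** Suppose $\sup h>0$. Move a maximizing sequence into a compact set by deck transformations. The corresponding translates of $h$ subconverge smoothly to a solution with a positive maximum. This is impossible because $R>0$. The same applies to $-h$, so $h=0$.

Thus $G/U$ is constant along the orbits of $T$. A punctured neighbourhood of $o$ is identified by $\Phi$ with the exterior of a gauge ball in $N$, and there $G/U\to1$ at infinity. Each point of this exterior is joined to infinity within it by a half-orbit of $T$. Hence $G=U$ near $o$.

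The minimum principle now gives $G\equiv U$, so $\Sigma=\{o\}$. Since $o$ was arbitrary, $\Phi$ is injective.

**Step 5: the mass.** By conformal covariance, a positive multiple $\mathsf G$ of the lifted Green function of $(M,g)$ has the following property: $\mathsf G-U$ is smooth near $o$, and its value at $o$ is a positive multiple of $A_p$.

The function $\mathsf G-U=\mathsf G-G$ satisfies the hypotheses of the minimum principle, with poles at the other lifts of $p$. If $\pi_1(M)\ne1$ it is therefore positive, and $A_p>0$.

If $\pi_1(M)=1$, then $\Phi$ is an equivalence $M\to S$. In this case $\mathsf G-G$ is a smooth solution on $M$, so it vanishes and $A_p=0$.

**Step 6: the holonomy group.** Identify $\Pi=\pi_1(M)$ with a discrete group of automorphisms of $S$, acting on $\mathcal O=\Phi(\widetilde M)$.

Choose a smooth function $d$ on $\widetilde M$ with bounded first and second derivatives, differing boundedly from the distance to $o$ in a lifted Riemannian metric. For small $\varepsilon>0$ we have $Le^{-\varepsilon d}>0$. The maximum principle gives $G\le Ce^{-\varepsilon d}$ away from $o$.

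For $\gamma=\nu\delta_sk\in\Pi\setminus\{1\}$, apply (2.3) at $y=\gamma o$ with the chart $k\circ\gamma^{-1}\circ\Phi$. This gives $s^a\le CU(y)=CG(y)$. Hence $\log(1/s)\ge c|\gamma|-C$, where $|\gamma|$ is word length. Up to a constant factor, $\log(1/s)$ is a Busemann function evaluated on the orbit of the base point in the hyperbolic space bounded by $S$. The orbit map is thus a quasi-isometric embedding, so $\Pi$ is convex cocompact.

Since $\mathcal O/\Pi$ is compact, $\mathcal O$ is closed in the domain of discontinuity. It remains to see that $\mathcal O$ is dense in $S$. If it missed a ball about $x_0\in N$, then $v=1-\varepsilon\Gamma(x_0^{-1}\Phi)$ would be positive for small $\varepsilon$. The function $Uv-G$ is a smooth solution on $\widetilde M$, so the minimum principle would give $Uv\ge G=U$. This is a contradiction. ∎

## 3. Proof of Theorem A

By [JL3, IP], strict inequality need only be proved for spherical $M$ not equivalent to $S$. We may assume $Y(M)>0$. We use a dual form of Schoen's test function argument [Sc].

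Choose a metric that is flat on a gauge ball $B$ centred at $p$, and let $G(x,y)$ be its Green kernel. The distribution $G(x,y)-\Gamma(y^{-1}x)$ is annihilated by the hypoelliptic operator $L_x+L_y$, so it is smooth. By Theorem B we may shrink $B$ so that
$$G(x,y)\ge\Gamma(y^{-1}x)+A_p/2\quad\text{on }B\times B,\qquad A_p>0 .$$

Let $u$ be the multiple of $1/U_S$ with $\|u\|_{2^*}=1$. Since the round metric is minimizing, $L_Nu=Y(S)u^{2^*-1}$. Put
$$u_\varepsilon=\varepsilon^{-a}u\circ\delta_{1/\varepsilon},\qquad f=u_\varepsilon^{2^*-1}\mathbf 1_B .$$
The convolution of $u_\varepsilon^{2^*-1}$ with $\Gamma$ is $u_\varepsilon/Y(S)$. Also $\int_{N\setminus B}u_\varepsilon^{2^*}=O(\varepsilon^Q)$ and $\int f\ge c\varepsilon^a$. Therefore
$$
\begin{aligned}
I:=\int_M fL^{-1}f&\ \ge\ \frac1{Y(S)}\Big(1-2\int_{N\setminus B}u_\varepsilon^{2^*}\Big)+\frac{A_p}2\Big(\int f\Big)^2\\
&\ \ge\ \frac1{Y(S)}-C\varepsilon^Q+c\,\varepsilon^{Q-2}.
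\end{aligned}
$$
So $I>1/Y(S)$ for small $\varepsilon$. Let $v=L^{-1}f$. Since $\|f\|_{2Q/(Q+2)}\le1$, Hölder's inequality gives $I\le\|v\|_{2^*}$. Hence
$$Y(M)\le I/\|v\|_{2^*}^2\le1/I<Y(S).$$

A minimizer now exists by [JL1, Wa] in the CR and qc cases. The usual argument also covers the OC case, as follows. A partition of unity $\sum\chi_i^2=1$ subordinate to spherical charts gives
$$\int vLv\ge Y(S)\|v\|_{2^*}^2-C\|v\|_2^2 .$$
Let $v\ge0$ be a weak limit of a normalized minimizing sequence, and put $\lambda=\int v^{2^*}$. The compact embedding into $L^2$ and the Brezis–Lieb lemma give
$$Y(M)\ge Y(M)\lambda^{2/2^*}+Y(S)(1-\lambda)^{2/2^*}.$$
Since $Y(M)<Y(S)$, this forces $\lambda=1$, so $v$ is a minimizer. It is bounded, positive and smooth by Moser iteration, the Harnack inequality and subelliptic regularity, as in [JL1]. ∎

## 4. An inequality for $(n,0)$-forms

From now on $M$ and $p$ are as in Theorem C, and $\hat M=M\setminus\{p\}$.

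### 4.1. Local formulas

Let $\theta$ be a contact form with Reeb field $T$. Let $Z_j$ be a unitary frame of $T^{1,0}$, with admissible dual coframe $\theta^j$. Repeated indices are summed. The Tanaka–Webster structure equations [Le] are
$$d\theta=i\theta^j\wedge\theta^{\bar j},\qquad d\theta^j=\theta^k\wedge\omega_k{}^j+A^j{}_{\bar k}\,\theta\wedge\theta^{\bar k},\qquad d\omega_l{}^l\equiv R_{j\bar k}\theta^j\wedge\theta^{\bar k}\pmod\theta .$$
Here $R=R_{j\bar j}$, $\nabla f=2\operatorname{Re}(f_jZ_{\bar j})$ and $b=2+2/n$.

The line bundle $E=\Lambda^n(T^{1,0})^*$ has the unit frame $e=\theta^1\wedge\dots\wedge\theta^n$. Put $e_j=Z_j\lrcorner\, e$ and
$$dV=\theta\wedge(d\theta)^n/n!=i^{n^2}\theta\wedge e\wedge\bar e .$$
We identify a section $\beta$ of $E$ with its coefficient in this frame. Subscripts denote covariant derivatives, and $0$ stands for $T$. Write $\nabla'\beta=(\beta_j)$, $\nabla''\beta=(\beta_{\bar j})$ and $\nabla_H=\nabla'+\nabla''$. The structure equations give
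$$\beta_{j\bar j}-\beta_{\bar jj}=in\beta_0+R\beta, \tag{4.1}$$
$$d(\beta\,\theta\wedge e)=\beta_{\bar j}\,\theta^{\bar j}\wedge\theta\wedge e. \tag{4.2}$$

Define $P\beta=i\beta_0-\beta_{\bar jj}$. By (4.1),
$$nP\beta=\beta_{j\bar j}-(n+1)\beta_{\bar jj}-R\beta. \tag{4.3}$$
Consequently
$$n\operatorname{Re}(\bar\beta P\beta)=(n+1)|\nabla''\beta|^2-|\nabla'\beta|^2-R|\beta|^2+\operatorname{div}\Xi(\beta), \tag{4.4}$$
where
$$\Xi(\beta)=\operatorname{Re}\big(\bar\beta\beta_jZ_{\bar j}-(n+1)\bar\beta\beta_{\bar j}Z_j\big).$$

The *Rumin lift* of $\beta$ is the $n$-form
$$\tilde\beta=\beta e-i\beta_{\bar j}\,\theta\wedge e_j .$$
Using $d\theta\wedge e_j=-i\theta^{\bar j}\wedge e$, we find
$$d\tilde\beta=\theta\wedge\Big(-i(P\beta)\,e+(\beta A^j{}_{\bar k}+i\beta_{\bar j\bar k})\,\theta^{\bar k}\wedge e_j\Big). \tag{4.5}$$
Wedging with $d\theta$ is injective on $\Lambda^{n-1}H^*$. So $\tilde\beta$ is the only $n$-form that restricts to $\beta$ on $H$ and satisfies $\theta\wedge d\tilde\beta=0$. In particular, it does not depend on $\theta$.

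### 4.2. The filling

If $n\ge2$, then $M$ is embeddable [BdM]. An embeddable $M$ bounds a strictly pseudoconvex domain $X$ in a projective manifold of dimension $n+1$ ([HL], [Lm, Theorem 8.1]). Fix a Kähler form $\kappa$ on this manifold. The boundary orientation of $M$ is that of $dV$. The following lemma is classical.

**Lemma 4.1.** *For $k\ge1$, every $\bar\partial$-closed $(n+1,k)$-form that is smooth on $\bar X$ equals $\bar\partial\varphi$, where $\varphi$ is smooth on $\bar X$ and orthogonal to $\ker\bar\partial$.*

*Proof.* By Kohn's solution of the $\bar\partial$-Neumann problem [FK], it suffices to show that a harmonic $(n+1,k)$-form $\psi$ vanishes. In this bidegree the Morrey–Kohn–Hörmander identity on a Kähler manifold has no curvature term. It gives $\nabla^{0,1}\psi=0$ in $X$, and $\psi=0$ along $M$. Thus the complex-linear Hodge dual of $\psi$ is a holomorphic form that vanishes along $M$, and so it is zero. ∎

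### 4.3. The inequality

Call a section $\beta$ of $E$ over $\hat M$ *exact* if it is the restriction of $\partial\gamma$, where $\gamma$ is a smooth $(n-1,0)$-form on $\bar X\setminus\{p\}$ with $\bar\partial\gamma=0$ near $p$. No growth condition is imposed at $p$.

Near $p$, uniqueness of the Rumin lift gives $\tilde\beta=d\gamma|_M$. Hence $d\tilde\beta$ and $P\beta$ have compact support in $\hat M$. For any contact form on $\hat M$ and exact sections $\beta,\beta'$, put
$$q(\beta,\beta')=\int_{\hat M}\overline{\beta'}\,P\beta\,dV,\qquad q(\beta)=q(\beta,\beta).$$

**Proposition 4.2.** *The form $q$ is Hermitian and nonnegative on exact sections. For each smooth $n$-form $\psi$ on $M$ there is a constant $C_\psi$ such that every exact $\beta$ satisfies*
$$\Big|\int d\tilde\beta\wedge\psi\Big|\le C_\psi\,q(\beta)^{1/2}. \tag{4.6}$$

*Proof.* By Stokes' theorem,
$$[\sigma,\sigma']=i^{n^2+1}\int_Md\sigma\wedge\overline{\sigma'}$$
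is a Hermitian form on smooth $n$-forms on $M$.

Put $\xi=\tilde\beta-d\gamma|_M$, and define $\xi'$ from $\beta'$ in the same way. These forms vanish near $p$, so $\int d\xi\wedge d\overline{\gamma'}=0$. Since $d\xi=d\tilde\beta$, formula (4.5) gives
$$q(\beta,\beta')=[\xi,\xi'].$$
In particular $q$ is Hermitian.

The form $\bar\partial\gamma$ extends smoothly by zero at $p$, and $\kappa\wedge\partial\bar\partial\gamma$ is a $\bar\partial$-closed $(n+1,2)$-form. Every $(n+1,1)$-form is $\kappa\wedge\alpha$ for a unique $(n,0)$-form $\alpha$. So Lemma 4.1 gives $\alpha$, smooth on $\bar X$, with
$$\kappa\wedge(\bar\partial\alpha+\partial\bar\partial\gamma)=0,\qquad \kappa\wedge\alpha\perp\ker\bar\partial. \tag{4.7}$$
The Hodge dual of $\kappa\wedge\alpha$ is a constant multiple of $\alpha$. Hence, for every smooth $(n+1,0)$-form $\Psi$ on $\bar X$,
$$0=\int_X\bar\partial\Psi\wedge\bar\alpha=\int_M\Psi\wedge\bar\alpha+(-1)^n\int_X\Psi\wedge\overline{\partial\alpha}.$$
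It follows that $\partial\alpha=0$ in $X$ and that $\alpha|_H=0$.

Set $\sigma=-\bar\partial\gamma-\alpha$. Then $\eta=d\sigma=-\partial\bar\partial\gamma-\bar\partial\alpha$ has type $(n,1)$, and it is primitive by (4.7). Stokes' theorem and the pointwise Hodge–Riemann relation give
$$[\sigma|_M,\sigma|_M]=-i^{(n+1)^2}\int_X\eta\wedge\bar\eta=\|\eta\|_{L^2(X)}^2. \tag{4.8}$$

Now compare $\sigma|_M$ with $\xi$. Their difference is smooth on $M$ and equals $(\partial\gamma-\alpha)|_M-\tilde\beta$ on $\hat M$. It vanishes on $H$ and is annihilated by contraction with $T^{0,1}$. Fixing a contact form $\theta_M$ on $M$, we can therefore write
$$\sigma|_M=\xi+\theta_M\wedge\mu,$$
with $\mu$ of type $(n-1,0)$. Since $\theta_M\wedge d\xi=0$, we have $[\xi,\theta_M\wedge\mu]=0$. Moreover
$$[\theta_M\wedge\mu,\theta_M\wedge\mu]=-i^{(n-1)^2}\int_M\theta_M\wedge d\theta_M\wedge\mu\wedge\bar\mu=-\|\mu\|_{L^2(M)}^2 .$$
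Together with (4.8), this gives
$$q(\beta)=\|\eta\|_{L^2(X)}^2+\|\mu\|_{L^2(M)}^2\ge0 .$$

Finally, $d\tilde\beta=\eta|_M-d(\theta_M\wedge\mu)$. Extend $\psi$ smoothly to $\bar X$. Then
$$\int_Md\tilde\beta\wedge\psi=\pm\int_X\eta\wedge d\psi\pm\int_M\theta_M\wedge\mu\wedge d\psi,$$
which proves (4.6). ∎

## 5. The mass

By Lewy's extension theorem, the functions in (1.1) extend holomorphically to $X$ near $p$, smoothly up to the boundary. They identify $\bar X$ locally with $\{\operatorname{Im}w'\ge|z'|^2+F\}$. Near the origin of this set, $w'$ vanishes only at the origin. We may therefore use the inverted coordinates
$$z=z'/w',\qquad w=-1/w',\qquad\text{and we put}\quad r=1/\rho .$$

Choose $\theta_M$ equal to $i\bar\partial(|z'|^2+F-\operatorname{Im}w')|_M$ near $p$. Let $G>0$ be its Green function with pole $p$, normalized by $G\sim\rho^{-2n}$. From now on we use the scalar-flat contact form
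$$\theta=G^{2/n}\theta_M\quad\text{on }\hat M .$$
The flat model is the hypersurface $\operatorname{Im}w=|z|^2$ with the form $\theta_N=\frac12dw-i\bar z_jdz_j$. Put $\tau=n+\frac12$.

**Lemma 5.1.** *Rescale the annulus $\{\lambda\le r\le2\lambda\}$ by $(z,w,\theta)\mapsto(z/\lambda,\,w/\lambda^2,\,\theta/\lambda^2)$. The resulting hypersurface and contact form differ from the flat model by $O(\lambda^{-\tau})$ in every $C^k$ norm.*

*If $\ell>2n$, then $G=\rho^{-2n}+A+O(\rho^\varepsilon)$ for some $A\in\mathbb R$ and $\varepsilon>0$. In that case the error is $O(\lambda^{-2n-\varepsilon})$ if $\theta$ is compared with $(1+A|w|^{-n})^{2/n}\theta_N$ instead.*

*Proof.* In the coordinates $(z',w')$, the rescaled hypersurface and the rescaled form $\theta_M$ differ from the flat ones by $O(\lambda^{-\ell})$ in every $C^k$ norm. Hence, for a cutoff $\chi$ equal to $1$ near $p$,
$$L_{\theta_M}(\chi\rho^{-2n})=c_n\delta_p+f,\qquad f=O(\rho^{\ell-2n-2}),\qquad c_n>0,$$
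with corresponding bounds on the derivatives of $f$.

The Green kernel is $O(d(x,y)^{-2n})$, where $d$ is the Carnot–Carathéodory distance [FS]. Since $\tau<\min(\ell,2n)$, integrating against this kernel gives $G-\rho^{-2n}=O(\rho^{\tau-2n})$. If $\ell>2n$, then $f\in L^s$ for all $s<Q$, so $G-\chi\rho^{-2n}$ is Hölder continuous [FS]. In both cases, interior estimates on the rescaled annuli bound the derivatives of the remainder.

The inversion intertwines the dilations and preserves the flat hypersurface. When $F=0$ it identifies $|w'|^{-2}\theta_M$ with $\theta_N$. The lemma now follows from
$$\theta=(G|w'|^n)^{2/n}\,|w'|^{-2}\theta_M,\qquad |w'|=\rho^2(1+O(\rho^\ell)).\qquad∎$$

In particular $r$ has bounded gradient in the Webster metric of $\theta$, so this Riemannian metric is complete.

Let $\hat\beta$ be the exact section defined by $\gamma=\chi\,z_1\,dz_2\wedge\dots\wedge dz_n$, where $\chi$ is now a cutoff on $\bar X$. Near $p$ it is the restriction of $dz_1\wedge\dots\wedge dz_n$, which is a parallel unit section in the flat model. By Lemma 5.1,
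$$|\hat\beta|=1+O(r^{-\tau}),\qquad |\nabla_H\hat\beta|=O(r^{-\tau-1}). \tag{5.1}$$
Since $2\tau+2>Q$, we have $\nabla_H\hat\beta\in L^2$.

**Definition.** The mass at $p$ is the outward flux
$$m(p)=\lim_{\lambda\to\infty}\int_{\{r=\lambda\}}\Xi(\hat\beta)\lrcorner\, dV .$$

Near $p$ we have $P\hat\beta=0$. So (4.4) says that $\operatorname{div}\Xi(\hat\beta)$ is the scalar curvature up to quadratic terms, as it is for the ADM integrand.

Put
$$\mathcal E(\beta)=(n+1)\|\nabla''\beta\|_2^2-\|\nabla'\beta\|_2^2 .$$
Integrating (4.4) shows that the limit defining $m(p)$ exists. It also shows that
$$n\,q(\beta)=\mathcal E(\beta)+m(p)\qquad\text{for every exact }\beta\text{ equal to }\hat\beta\text{ near }p. \tag{5.2}$$

**Lemma 5.2.** *Changing the chart (1.1) multiplies $m(p)$ by a positive constant. If $\ell>2n$, then $m(p)=c_nA$.*

*Proof.* The form $\theta$ is unique up to a constant factor. Dilating the chart rescales $\theta$ and $m(p)$ by positive constants. So it suffices to compare two charts that give the same $\theta$.

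Let $\hat\beta$ and $\hat\beta'$ be the corresponding sections. By (5.1), their ratio has horizontal gradient $O(r^{-\tau-1})$, and its modulus tends to $1$. Integrating along horizontal curves through dyadic annuli shows that
$$\zeta=\hat\beta'-c\hat\beta=O(r^{-\tau})$$
for a constant $c$ with $|c|=1$. Since $q$ is Hermitian,
$$q(\hat\beta')-q(\hat\beta)=2\operatorname{Re}q(c\hat\beta,\zeta)+q(\zeta,\zeta).$$
Integrate the right side by parts using (4.3). The boundary terms are $O(\lambda^{2n-2\tau})$ and tend to zero. So $n$ times the right side is $\mathcal E(\hat\beta')-\mathcal E(\hat\beta)$. By (5.2) the two masses agree.

If $\ell>2n$, Lemma 5.1 lets us compute the flux on the flat hypersurface with $\theta=u^{2/n}\theta_N$, where $u=1+A|w|^{-n}$. There the form $u^{-2/n}\hat\beta\,\theta\wedge e$ is closed, and $|\hat\beta|=1/u$. By (4.2),
$$\hat\beta_{\bar j}=\tfrac2n(\log u)_{\bar j}\,\hat\beta,\qquad \hat\beta_j=-\big(2+\tfrac2n\big)(\log u)_j\,\hat\beta .$$
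Thus $\Xi(\hat\beta)=-b\,u^{-2}\nabla\log u$. Its limiting flux is $c_nA$, because $L_N|w|^{-n}=c_n\delta_0$. ∎

In particular, the sphere has mass zero.

## 6. Proof of Theorem C

By (5.2) and Proposition 4.2, $m(p)\ge-\mathcal E(\beta)$ for every exact $\beta$ equal to $\hat\beta$ near $p$. We shall construct a limit of such sections with $\nabla''\beta=0$.

Let $\mathcal H$ be the completion of $C_c^\infty(\hat M,E)$ in the norm $\|\nabla_H\beta\|_2$. Since $R=0$ and $Y(M)>0$, Kato's inequality embeds $\mathcal H$ in $L^{2^*}$. A smooth section that is $O(r^{-\tau})$, with horizontal derivative $O(r^{-\tau-1})$, belongs to $\mathcal H$. This follows by cutting it off, since $\tau>n$.

Let $\mathcal W$ be the $L^2$ closure of $\nabla''C_c^\infty(\hat M,E)$. It contains $\nabla''\mathcal H$.

**Step 1: $\nabla''\hat\beta\in\mathcal W$.** Put $\Omega=\frac12dw\wedge dz_1\wedge\dots\wedge dz_n$. The form $\bar\partial(\chi\Omega)$ extends smoothly by zero at $p$. By Lemma 4.1 it equals $\bar\partial\Psi$, with $\Psi$ smooth on $\bar X$. Define a section $\beta^\Omega$ by
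$$(\chi\Omega-\Psi)|_{\hat M}=\beta^\Omega\,\theta\wedge e .$$
The left side is closed, so $\nabla''\beta^\Omega=0$ by (4.2).

In the flat model $\Omega=\theta_N\wedge dz_1\wedge\dots\wedge dz_n$. Near $p$, the form $\Psi$ is a smooth function on $\bar X$ times $w^{-n-2}\Omega$. Lemma 5.1 therefore shows that $\hat\beta-\beta^\Omega$ is $O(r^{-\tau})$, with horizontal derivative $O(r^{-\tau-1})$. So this difference lies in $\mathcal H$, and
$$\nabla''\hat\beta=\nabla''(\hat\beta-\beta^\Omega)\in\mathcal W .$$

**Step 2: solving with exact sections.** Let $\mathcal V_0$ be the space of exact sections defined by forms $\gamma$ that vanish near $p$. Let $\mathcal V$ be its closure in $\mathcal H$. We claim that
$$\nabla''\mathcal V=\mathcal W. \tag{6.1}$$

For $\beta\in\mathcal V_0$, identity (4.4) and Proposition 4.2 give $\mathcal E(\beta)=nq(\beta)\ge0$. Equivalently,
$$\|\nabla_H\beta\|_2^2\le(n+2)\|\nabla''\beta\|_2^2 .$$
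Hence $\nabla''\mathcal V$ is a closed subspace of $\mathcal W$.

If $\gamma|_H=\gamma^je_j$, the corresponding exact section is $\gamma^j{}_{,j}$. Every compactly supported section $\gamma^je_j$ arises in this way. Therefore
$$\mathcal V_0=(\nabla'')^*C_c^\infty(\hat M,E\otimes\Lambda^{0,1}).$$
So if $\varphi\in\mathcal W$ is orthogonal to $\nabla''\mathcal V$, then $\nabla''(\nabla'')^*\varphi=0$ as a distribution.

Consider the operator
$$D=\begin{pmatrix}0&(\nabla'')^*\\ \nabla''&0\end{pmatrix}\quad\text{on }E\oplus(E\otimes\Lambda^{0,1}).$$
It is a symmetric first-order operator with bounded symbol on a complete Riemannian manifold. By Chernoff's theorem [Cf], which does not require ellipticity, all its powers are essentially self-adjoint on $C_c^\infty$. Hence every $L^2$ distributional solution of $D^2v=0$ satisfies $Dv=0$.

Taking $v=(0,\varphi)$ gives $(\nabla'')^*\varphi=0$. Thus $\varphi\perp\mathcal W$, so $\varphi=0$. This proves (6.1).

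**Step 3: positivity.** By Steps 1 and 2 there is $\beta\in\hat\beta+\mathcal V$ with $\nabla''\beta=0$. Choose $\beta^\nu\in\hat\beta+\mathcal V_0$ with $\beta^\nu-\beta\to0$ in $\mathcal H$. Applying (5.2) to $\beta^\nu$ and passing to the limit gives
$$m(p)=\|\nabla'\beta\|_2^2+n\lim_{\nu\to\infty}q(\beta^\nu)\ \ge\ 0. \tag{6.2}$$

**Step 4: zero mass forces zero torsion and Ricci curvature.** Suppose $m(p)=0$. By (6.2), $\nabla_H\beta=0$ and $q(\beta^\nu)\to0$. By (4.1) also $\beta_0=0$, so $\beta$ is smooth and parallel. It is nonzero, because $\beta-\hat\beta\in L^{2^*}$ while $|\hat\beta|\to1$. So $E$ is flat, and $R_{j\bar k}=0$.

By (4.6), $d\tilde\beta^\nu\to0$ as distributions on $\hat M$. Hence $d\tilde\beta=0$, and (4.5) gives $A^j{}_{\bar k}=0$.

**Step 5: rigidity.** Since the torsion vanishes, the Reeb flow preserves the pseudohermitian structure. Its local orbit spaces are Kähler manifolds whose curvature is the Tanaka–Webster curvature. They are Ricci-flat, and hence real analytic.

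The norm of the curvature is constant along Reeb orbits, and it tends to zero at infinity by Lemma 5.1. The same lemma gives $T(\operatorname{Re}w)=2+O(r^{-\tau})$. So, for large $t_0$, every forward orbit that starts in $\{\operatorname{Re}w>t_0\}$ stays in this set and tends to infinity. The curvature therefore vanishes on this open set. By analyticity it vanishes on all of $\hat M$.

Thus $\hat M$ is complete and locally isomorphic to the Heisenberg group $N$, so its universal cover is $N\cong\mathbb R^{2n+1}$. The end of $\hat M$ is diffeomorphic to $S^{2n}\times\mathbb R$ and is simply connected. It therefore lifts to one end for each element of $\pi_1(\hat M)$. Since $N$ has only one end, $\hat M\cong N=S\setminus\{\infty\}$.

By continuity the Chern tensor (the Cartan tensor if $n=1$) vanishes at $p$ too, so $M$ is spherical. By Liouville's theorem the equivalence $\hat M\to S\setminus\{\infty\}$ extends to a local equivalence $M\to S$. This is a covering of a simply connected manifold, and hence a CR equivalence. ∎
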